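\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PL}{\mathit{PL}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\title{Polyhedra of branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the branch sets of piecewise linear branched coverings of the $n$-sphere, $n\ge3$, as subsets of the source manifold. A non-empty polyhedron in a closed connected orientable $n$-manifold is such a set if and only if it is purely $(n-2)$-dimensional, has no free face and has stably parallelisable complement. The possible local degrees are determined as well. We also show that a polyhedron in the sphere is the branch set of a self-map of bounded length distortion if and only if it is purely $(n-2)$-dimensional.
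\end{abstract}
\maketitle

\section{Introduction}
A continuous map $f$ between $n$-manifolds is called a \emph{branched covering} if it is open and has discrete fibres. A point of the source at which $f$ is not a local homeomorphism is a \emph{branch point}, and these points form the \emph{branch set} $B_f$. Since Alexander \cite{Al} showed that every closed orientable piecewise linear (PL) manifold is a branched covering of the sphere, topologists have mostly studied the image $f(B_f)$. Much less is known about $B_f$ itself. In his ICM address \cite[\S3]{He}, Heinonen raised the problem of describing the allowable branch sets of quasiregular maps; it is restated in \cite{KLT,LP}.

In this paper we solve this problem for polyhedra, in every dimension $n\ge3$, for two classes of quasiregular maps. A non-empty subpolyhedron $B$ of a closed connected orientable PL manifold $M^n$ is the branch set of a PL branched covering $M\to S^n$ if and only if $B$ is purely $(n-2)$-dimensional, has no free face, and $M\smallsetminus B$ is stably parallelisable (Theorem~\ref{thm:set}). We find in fact all the possible local degrees along its $(n-2)$-simplices (Theorem~\ref{thm:main}). In particular every knot of codimension two in $S^n$ is a branch set, with any local degree $e\ge2$. For self-maps of $S^n$ of bounded length distortion (BLD), purity is the only condition (Theorem~\ref{thm:bld}). For $n=3$ this gives the polyhedral branch sets of all quasiregular self-maps. We say nothing about wild sets.

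The earlier results on $B_f$ known to us are mainly restrictions on its size \cite{CH,Va,MRV} and examples in which it \emph{contains} a wild Cantor set \cite{HR,PW}. Luisto and Prywes \cite{LP} recognise PL maps by the image $f(B_f)$, and Bian and Zheng \cite{BZ} prescribe the local degrees over finitely many points. Extension theorems such as those of \cite{BE,PW} create further branching as they need it, and the difficulty here is to allow none. Our statement is closer in kind to the theorems of Eliashberg \cite{El} and Saeki \cite{Sa} on maps with prescribed singular sets, and from them we take the idea of correcting a singular set by surgery.

The proof has two main parts. The first is an $h$-principle: a system of local models for a branched covering can be deformed into a global one with the same branch set, provided that a certain bundle is stably trivial (Theorem~\ref{thm:real}). Immersion theory does this at the cost of some small unknotted spheres of branch points, which we then absorb into the given set. The second part constructs the local models by applying the first to the links of simplices (Proposition~\ref{prop:exist}).

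Unless the contrary is stated, all manifolds, maps, isotopies and microbundles are PL. For regular neighbourhoods and unknotted ball pairs we follow \cite[Chapters 3 and 4]{RS}.

\section{Branch points}
Let $f$ be a simplicial branched covering of $n$-manifolds. Near an interior point of a simplex of codimension $k$, it is the product of the identity of $\R^{n-k}$ and the cone on a branched covering $S^{k-1}\to S^{k-1}$ of links. For $k=1$ this is a homeomorphism. For $k=2$ the cone is the $e$-fold winding map $w_e$ of the plane, for some $e\ge1$. A point at which $f$ is equivalent to $\id\times w_e$, $e\ge2$, will be called an \emph{ordinary branch point of degree $e$}.

A \emph{divisor} is a sum $R=\sum m_\sigma\sigma$ of unoriented $(n-2)$-simplices with non-negative integer coefficients, considered up to subdivision. Its support is denoted by $|R|$. The \emph{ramification divisor} of $f$ is $R_f=\sum(e_\sigma-1)\sigma$, where $e_\sigma$ is the local degree along $\sigma$. As $S^{k-1}$ is simply connected for $k\ge3$, induction on $k$ gives $B_f=|R_f|$.

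By a \emph{framing} of a microbundle we mean a stable trivialisation. Spheres carry their standard framings, and we regard $S^n\times\R$ as a framed open subset of $S^{n+1}$. Recall that $\pi_1(\PL)=\Z/2$ and $\pi_2(\PL)=0$. Given a subcomplex $B$ of codimension two in a closed $n$-manifold $M$, let $E\subset M\smallsetminus B$ be the union of the cells dual to the simplices not contained in $B$. For a framing $\varphi$ of $\tau M|_E$, let $o_\varphi(\sigma)\in\Z/2$ be the obstruction to extending $\varphi$ over the $2$-cell dual to $\sigma$. Then $o_\varphi$ is a cocycle representing $w_2(M)$.

\begin{proposition}\label{prop:nec}
Let $M$ be a closed $n$-manifold, $n\ge3$. The ramification divisor $R$ of a branched covering $f\colon M\to S^n$ satisfies the following.
\begin{enumerate}
\item[(R1)] Among the coefficients of the $(n-2)$-simplices containing a given $(n-3)$-simplex, none exceeds the sum of the others.
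\item[(R2)] Modulo $2$, $R$ is a cycle Poincar\'e dual to $w_2(M)$.
\item[(R3)] $M\smallsetminus|R|$ is stably parallelisable.
\end{enumerate}
\end{proposition}

\begin{proof}
On the link of an $(n-3)$-simplex, $f$ is a branched covering $S^2\to S^2$ of some degree $d$. The coefficients in question are at most $d-1$ and have sum $2d-2$, whence (R1). Since $f$ immerses $M\smallsetminus|R|$, it induces a framing $\varphi$ there, whence (R3). The image of a meridian under $w_e$ has rotation number $e$, so $o_\varphi(\sigma)\equiv e_\sigma-1$. This gives (R2).
\end{proof}

\begin{lemma}\label{lem:frame}
If $R$ satisfies {\rm(R2)} and {\rm(R3)}, then, for $B=|R|$, there is a framing $\varphi$ of $\tau M|_E$ with $o_\varphi(\sigma)\equiv m_\sigma$ for all $\sigma$.
\end{lemma}

\begin{proof}
For any framing $\varphi$, the cocycles $o_\varphi$ and $m$ differ by a coboundary $\delta c$. Both vanish on $E$, which contains the dual $1$-skeleton, so $c$ is a cocycle on $E$. Represent it by a map $E\to\R P^\infty$ and compose with a map $\R P^\infty\to SO\to\PL$ that is bijective on $\pi_1$. Twisting $\varphi$ by the composite changes $o_\varphi$ by $\delta c$.
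\end{proof}

In dimension two we shall use the classical operation of \emph{bubbling} the identity of $S^2$ along an arc: we slit $S^2$ along the arc and glue in a second slit sphere crosswise. This raises the local degree by one at both ends. The source is again a sphere, and the map need only be changed in a thin lens around the arc.

\begin{lemma}\label{lem:two}
Let $p_1,\dots,p_l\in S^2$ be distinct, and let $m_1,\dots,m_l$ be positive integers with sum $2r$ and $m_i\le r$. Then $\sum m_ip_i$ is the ramification divisor of a branched covering $S^2\to S^2$.
\end{lemma}

\begin{proof}
This is well known. Put the points on a circle. Join a point with the largest coefficient to the next point with a positive coefficient, and lower both coefficients by one. No third coefficient can equal $r$, so the hypothesis persists and we may repeat. The arcs obtained can be drawn with disjoint interiors, and $m_i$ of them end at $p_i$. Bubble along all of them.
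\end{proof}

\section{Branched structures and immersions}
The following is a special kind of Haefliger structure \cite{Ha}.

\begin{definition}
A \emph{branched structure} $\A$ on an $n$-manifold $X$ is a maximal atlas of open discrete maps $\phi_i\colon X_i\to\R^n$, defined on open sets covering $X$, such that near each point of $X_i\cap X_j$ we have $\phi_i=\gamma\circ\phi_j$ for a germ $\gamma$ of a homeomorphism. A map to an $n$-manifold is an \emph{$\A$-map} if it is locally a chart followed by an open embedding.
\end{definition}

A branched structure has a well-defined ramification divisor. Every branched covering induces a branched structure, and the product of a manifold with $X$ carries a product structure. The germs $\gamma$ are unique because the charts are open, so they glue the microbundles $\phi_i^*\tau\R^n$ into a microbundle $\tau\A$. A \emph{framing of $\A$} is a framing of $\tau\A$, and a \emph{formal map} is a microbundle map $\Phi\colon\tau\A\to\tau S^n$. Thus $\Phi$ is a family of germs $\Phi_x$ of $\A$-maps. An $\A$-map $f$ to $S^n$ defines the formal map $df$, where $d_xf$ is its germ at $x$. A formal map defines a framing.

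We need two classical theorems. In the first, $\R^n$ has its unbranched structure.

\begin{theorem}[Haefliger--Poenaru \cite{HP}]\label{thm:hp}
Let $Y'\subset Y\subset\R^n$ be compact polyhedra with $\dim Y<n$.
\begin{enumerate}
\item[(a)] Suppose that a formal map over $Y$ agrees over $Y'$ with the differential of an immersion $g'$ of a neighbourhood of $Y'$ into $S^n$. Then it is homotopic, relative to $Y'$, to the differential of an immersion of a neighbourhood of $Y$ that equals $g'$ near $Y'$.
\item[(b)] A homotopy of formal maps over $Y$ between the differentials of two such immersions can be deformed, with fixed ends, to the differential of a regular homotopy between them, defined near $Y$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{see \cite[Essay V, \S5]{KS}}]\label{thm:stab}
For all $n$ we have $\pi_i(\PL/O,\PL_n/O_n)=0$ for $i\le n$.
\end{theorem}

Equivalently, $O/O_n\to\PL/\PL_n$ is $n$-connected. Hence so is the map $S^n=O_{n+1}/O_n\to\PL/\PL_n$, which classifies $\tau S^n$ with its framing. Therefore \emph{every framing of a branched structure is homotopic to one given by a formal map}.

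On a closed manifold a formal map cannot in general be deformed to a differential. The failure can, however, be confined to balls of one simple type, which play the role of the wrinkles of \cite{EM}.

\begin{definition}
Let $U'\subset\Int U$ be concentric $(n-1)$-cubes, and let $U\times[-2,2]$ be embedded in $S^n$. Let $h_u$, $0\le u\le1$, be an isotopy of $S^n$ with $h_0=\id$, supported in the interior of $P=U'\times[-1,1]$. Let $G=U\times[a,b]$ with $-1<a<b<1$, and let $s\colon[a,b]\to[0,1]$ be $0$ near $a$ and $1$ near $b$. A ball in $X$, disjoint from the branch set, is a \emph{hole} of $\Phi$ if it can be identified with such a $G$ so that
\[
\Phi_{(v,t)}=d_{(v,t)}h_{s(t)}.
\]
\end{definition}

Near $\partial G$ this is a differential: that of $h_1$ near $U\times b$, and that of the identity near the other faces.

\begin{proposition}\label{prop:holes}
On a closed manifold $X$ with a branched structure $\A$, every formal map $\Phi$ is homotopic to one that is the differential of an $\A$-map outside finitely many disjoint holes.
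\end{proposition}

\begin{proof}
Triangulate $X$ so that the branch set is a subcomplex and each closed simplex $\sigma$ lies in the domain of a chart $\phi$ that is injective on $\sigma$. The germs of $\A$-maps along $\sigma$ are then exactly the maps $g\circ\phi$, where $g$ is a germ of an immersion along $\phi(\sigma)$; the same holds along $\partial\sigma$. Applying Theorem~\ref{thm:hp}(a) to one simplex after another, we arrange that $\Phi=df$ near the $(n-1)$-skeleton, for an $\A$-map $f$.

Now fix an $n$-simplex. Take a ball in its interior so large that $\Phi=df$ near the boundary $V$ of the ball and outside it. Over a neighbourhood of the ball there is a homotopy $\Phi^u$ from the differential of an embedding to $\Phi$. By Theorem~\ref{thm:hp}(b) we may assume that $\Phi^u=dF_u$ on a bicollar $V\times[-3,3]$, for a regular homotopy $F_u$.

We break $F_u$ into small moves, as in \cite{HZ}. A locally injective PL map is locally bi-Lipschitz. So, in fixed metrics, there are $c,c',\delta>0$ with
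\[
|F_u(x)-F_u(y)|\ge c|x-y|\quad\text{if }|x-y|\le\delta,\qquad
|F_u(x)-F_{u'}(x)|\le c'|u-u'|.
\]
If a function $\theta$ with values in $[0,1]$ has Lipschitz constant less than $c/c'$, then $x\mapsto F_{\theta(x)}(x)$ is injective on every set of diameter at most $\delta$.

Choose pairs of concentric cubes $U_i'\subset\Int U_i\subset V$, $1\le i\le k$, such that the interiors of the $U'_i$ cover $V$. After shrinking the bicollar and rescaling its coordinate, we may assume that each $U_i\times[-2,2]$ has diameter at most $\delta$. Take a partition of unity $\rho_0,\dots,\rho_k$ on the bicollar such that $\rho_0=0$ on $V\times[-\frac12,\frac12]$ and $\rho_i$ is supported in the interior of $U_i'\times[-1,1]$ for $i\ge1$. Let $\theta_u$ be the path from $0$ to $1$ that runs in order through the \emph{steps}
\[
\tfrac1N\bigl(j+\rho_0+\dots+\rho_{i-1}+\min(\lambda,\rho_i)\bigr),\quad 0\le\lambda\le1
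\qquad(0\le j<N,\ 0\le i\le k).
\]
For large $N$ the Lipschitz constants of the $\theta_u$ are less than $c/c'$, so $F'_u(x)=F_{\theta_u(x)}(x)$ is a regular homotopy. It is homotopic to $F_u$ with fixed ends: truncate $\theta_u$ to the interval $[u-w,u+w]$ and let $w$ decrease from $1$ to $0$. Hence we may assume that $\Phi^u=dF'_u$ on $V\times[-2,2]$.

During a step with $i=0$, nothing moves on $V\times[-\frac12,\frac12]$. During a step with $i\ge1$, the maps $F'_u$ embed $U_i\times[-2,2]$ and are stationary outside $\supp\rho_i$. On this box they therefore differ from the first of them by an isotopy of $S^n$ supported in the image of $\supp\rho_i$.

Finally, $\Phi$ is homotopic to $x\mapsto\Phi^{s(x)}_x$, where $s$ is $0$ on the inner side of $V\times[-\frac12,\frac12]$, is $1$ on the outer side, and depends only on the collar coordinate in between. Let $s$ run through the steps in the interiors of disjoint intervals $[a,b]\subset(-\frac12,\frac12)$ and be locally constant elsewhere. Each step with $i\ge1$ gives a hole $U_i\times[a,b]$, and outside these holes the formal map is a differential.
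\end{proof}

\section{Bubbles and bands}\label{sect:moves}
From now on $n\ge3$. We fix $e\ge2$ and describe two local modifications, each together with an $(n+1)$-dimensional trace. For a ball $G\subset X$ we write $J(G)=(G\times0)\cup(\partial G\times[0,1])$.

The first modification fills a hole $G\subset S^n$. Choose a concentric cube $U''$ with $U'\subset\Int U''$ and $U''\subset\Int U$, and put $F=U''\times\{(a+b)/2\}\subset\Int G$. Let $D\subset S^{n+1}$ be the ball bounded by $S^n\times1$ that contains $S^n\times0$. Then
\[
Z=(F\times\tfrac12)\cup(\partial F\times[\tfrac12,1])
\]
is an unknotted $(n-1)$-ball in $D$. Let $\pi\colon\widetilde D\to D$ be the $e$-fold cyclic covering branched along $Z$. The closure of $D\smallsetminus(G\times[0,1])$ is a ball disjoint from $Z$. Choose one of its $e$ lifts, and let $H$ be the closure of the complement of that lift.

The pair $(H,\pi^{-1}Z)$ is an unknotted ball pair. Its boundary consists of a copy of $J(G)$ and the ball $\widetilde G=H\cap\partial\widetilde D$, which contains the sphere $\Sigma=\pi^{-1}(\partial Z)$ and $e-1$ lifts of $S^n\smallsetminus G$. Near $J(G)$ the map $\pi$ identifies $H$ with $G\times[0,1]$. So we can substitute $H$, with the structure induced by $\pi$, for $G\times[0,1]$ in $X\times(-\infty,1]$. We continue structures beyond the boundary as products.

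\begin{lemma}\label{lem:bubble}
There is a map $g\colon\widetilde G\to S^n$ that induces the same structure as $\pi$ and satisfies $dg=\Phi$ near $\partial\widetilde G=\partial G$. The formal maps $\Phi\times1$ over $J(G)$ and $dg\times1$ over $\widetilde G$ extend to a formal map from $H$ to $S^{n+1}$. If $h_u\equiv\id$, then $g=\pi$.
\end{lemma}

\begin{proof}
The ball $P\subset S^n=\partial D$ misses $\partial F$, so it has $e$ disjoint lifts. The faces $U'\times a$ and $U'\times b$ of $\widetilde G$ lie in different lifts, because a segment joining them in $P\cap G$, closed up outside $G$, links $\partial F$ once. Define $g_u$ to be $h_u\circ\pi$ on the lift containing $U'\times b$ and $\pi$ elsewhere. Then $g=g_1$ has the first two properties. Consider the formal map over $\partial H$ given by $d_{(v,t)}h_{\min(u,s(t))}\times1$ over $J(G)$ and by $dg_u\times1$ over $\widetilde G$. For $u=1$ it is the given one. For $u=0$ it is $d\pi$, which extends over $H$.
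\end{proof}

The second modification joins two sheets of the branch set.

\begin{definition}
Let $f\colon X\to Y$ be a branched covering of closed $n$-manifolds. An arc $\alpha$ joining two ordinary branch points of degree $e$ is \emph{good} if $f$ is injective on $\alpha$, and the component $\Gamma$ of $f^{-1}f(\alpha)$ containing $\alpha$ is a tree with no further branch point.
\end{definition}

Thus $\Gamma$ consists of $\alpha$ and $e-1$ other lifts of $f(\alpha)$ at each end. Let $Q'$ be a small derived neighbourhood of $f(\alpha)$, and let $Q$ be the component of $f^{-1}(Q')$ containing $\Gamma$. The pair $(Q',f(B_f\cap Q))$ is a boundary connected sum of two unknotted ball pairs, so the fundamental group of its complement is free on two meridians. Their monodromies in the $(2e-1)$-fold covering $Q\to Q'$ are $e$-cycles with exactly one common letter. Hence, up to equivalence, \emph{the covering $Q\to Q'$ depends only on $n$ and $e$}.

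\begin{lemma}\label{lem:band}
Let $\alpha$ be a good arc. In $X\times(-\infty,1]$ one can replace $Q\times[0,1]$ by an unknotted ball pair $(C,Z)$, attached along $J(Q)$, so that $f\times\id$ extends over $C$ to a branched covering of $Y\times(-\infty,1]$ whose divisor in $C$ is $(e-1)Z$.

If $n=3$, we can arrange that the covering on the new boundary is a map $X\to Y$ which equals $f$ outside $Q$ and whose branch set is obtained from $B_f$ by surgery along any prescribed thin band with core $\alpha$.
\end{lemma}

\begin{proof}
The polynomial map
\[
(z,q)\longmapsto\Bigl(\int_0^z(\zeta^2-q)^{e-1}d\zeta,\ q\Bigr)
\]
of $\C^2$ is weighted homogeneous, and the preimage of $0$ is $0$. On the orbit spaces of the $\R_+$-actions it induces a covering $T\colon S^3\to S^3$ of degree $2e-1$, branched over a torus knot. We make $T$ PL by lifting a triangulation. Its branch set is the trivial knot $\{z^2=q\}$, along which the local degree is $e$. For $e=2$ this is the model of the Montesinos move \cite{Mo}. The arc $\beta=\{q=1,\ z\in[-1,1]\}$ is good. Indeed, for $q=1$ the first component is a polynomial in $z$ that is monotone on $[-1,1]$ and has critical points $\pm1$ only.

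For $n>3$ replace $T$ by its join with the identity of $S^{n-4}$. The branch set is still an unknotted sphere, and $\beta$ is still good. Let $Q_T\to Q'_T$ be the covering associated with $\beta$. Its degree is $2e-1$, so $Q_T=T^{-1}(Q'_T)$.

The covering $J(Q)\to J(Q')$ is equivalent to $Q\to Q'$, and hence to $Q_T\to Q_T'$. Extend the homeomorphism $Q'_T\to J(Q')$ to a homeomorphism from the cone on $S^n$ onto $Q'\times[0,1]$. Let $C$ be the cone on the source of $T$, attached by $Q_T\cong J(Q)$ and mapped by the cone on $T$. This proves the first assertion.

For $n=3$ we may take $Q_T=\{\operatorname{Re}q\ge0\}$. On the new boundary $Q$ has been replaced by the complementary ball, which we identify with $Q_T$ by the reflection $q\mapsto-\bar q$. The $2$-braid $\{z^2=q\}$ is thus replaced by $\{z^2=-\bar q\}$. These braids differ by a half twist, that is, by surgery along a band with core $\beta$. Rotating one summand of $Q'$ through $180^\circ$ about $f(\alpha)$ inverts one of the two meridians. It therefore lifts to a homeomorphism of $Q$ which preserves $\alpha$ and adds a half twist to every band along $\alpha$. Composing our identification with its powers, we obtain all bands with core $\alpha$.
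\end{proof}

\section{Realisation of branched structures}

\begin{theorem}\label{thm:real}
Let $X$ be a closed connected $n$-manifold, $n\ge3$, and let $\A$ be a framed branched structure on $X$ with divisor $R\ne0$. Then there are a branched covering $f\colon X\to S^n$ and a framed branched structure on $X\times\R$, with divisor $R\times\R$, such that
\begin{enumerate}
\item[(a)] near $X\times(-\infty,0]$ it is $\A\times\R$ with the given framing, and
\item[(b)] near $X\times[1,\infty)$ it is induced, with its framing, by $f\times\id$.
\end{enumerate}
In particular $R_f=R$.
\end{theorem}

\begin{proof}
Put $B=|R|$, and let $e$ be the degree of some ordinary branch point. Represent the framing by a formal map as in Proposition~\ref{prop:holes}, with holes $G_1,\dots,G_r$. Filling them by Lemma~\ref{lem:bubble}, we obtain a branched covering $f_1\colon X_1\to S^n$ with branch set $B\cup\Sigma_1\cup\dots\cup\Sigma_r$. We want to join the spheres $\Sigma_j$ to $B$. An arbitrary arc need not be good, so we first add one more sphere.

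Choose ordinary branch points $a_0\in B$ and $a_j\in\Sigma_j$ of degree $e$, a point $x$ outside $B$ and the $\widetilde G_j$, and an arc from $x$ to each $a_j$. We require that the $j$th arc miss $\widetilde G_i$ for $i\neq j$ and, if $j\ge1$, cross $\partial G_j$ once, transversally. Since $n\ge3$, general position allows us to assume that the arcs meet only at $x$, that $f_1$ is injective on their union, and that the $a_j$ are the only points of this union mapped into $f_1(B_{f_1})$.

Let $G_0$ be a small ball about $x$, embedded by $f_1$ and meeting each arc in an initial segment. We take it so small that $f_1(G_0)$ misses $f_1(B_{f_1})$ and the images of the remaining parts of the arcs. It is a hole with $h_u\equiv\id$. Filling it, we get $f_2\colon X_2\to S^n$, with one more sphere $\Sigma_0$. Prolong the remaining parts of the arcs into $\widetilde G_0$ by lifting disjoint arcs of $f_1(G_0)$ that lead from its boundary to $f_2(\Sigma_0)$. This gives arcs $\alpha_0,\dots,\alpha_r$ from $\Sigma_0$ to $a_0,\dots,a_r$, with disjoint embedded images.

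Each $\alpha_j$ is good. Indeed, its image contains no branch value in its interior, and there is only one branch point over its initial point. The $e$ lifts starting at that branch point enter the $e$ lifts of $S^n\smallsetminus f_1(G_0)$. One of them is $\alpha_j$; the others stay in $\widetilde G_0$ and end at unbranched points. Consequently the other lifts through $a_j$ also have unbranched opposite ends.

Apply Lemma~\ref{lem:band} to all the $\alpha_j$. Stacking the traces of the two modifications and adding a collar, we get an $(n+1)$-manifold $W$ with a branched structure. Its lower end is $\A\times\R$, and its upper end is induced by $f_3\times\id$ for a branched covering $f_3\colon X_3\to S^n$. By Lemmas~\ref{lem:bubble} and~\ref{lem:band}, the formal maps at the two ends extend to a formal map from $W$ to $S^{n+1}$, so the framings extend. It remains to show that the compact part of $W$ between the two ends, with its divisor, is homeomorphic to $(X,R)\times[0,1]$ relative to a neighbourhood of the bottom.

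After straightening corners and absorbing collars, this part is obtained from $(X,B)\times[0,1]$ as follows. First attach the unknotted pairs $H_j$ along $G_j\times1$. Then attach the unknotted pairs $C_j$ along the regular neighbourhoods $Q_j\subset X_2$ of the trees $\Gamma_j$. Each $\Gamma_j$ collapses to $\alpha_j$ away from the branch set. By an isotopy preserving the branch set, we may therefore assume that $Q_j$ is a small regular neighbourhood of $\alpha_j$. Then $\partial G_j$ cuts $Q_j$, along an unbranched disc, into two unknotted ball pairs: $Q_j^+\subset\widetilde G_j$ and $Q_j^-$.

For $j\ge1$, the union $H_j\cup C_j$ consists of two unknotted ball pairs glued along the unknotted face $Q_j^+$, so it is an unknotted ball pair. It meets the rest in $(G_j\times1)\cup Q_j^-$, which is an unknotted ball pair in the boundary of both. Removing it is an elementary shelling of pairs, and so does not change the homeomorphism type. Once these pieces are removed, the same argument removes $H_0\cup C_0$. The homeomorphisms are supported near the removed pieces, where the branch set is locally flat with constant coefficient $e-1$. Hence they preserve the divisor.
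\end{proof}

\section{Construction of branched structures}

\begin{proposition}\label{prop:exist}
Let $R$ be a divisor on a closed $n$-manifold $M$, $n\ge3$, satisfying {\rm(R1)--(R3)}. Then $M$ has a framed branched structure with divisor $R$.
\end{proposition}

\begin{proof}
Let $K$ be a triangulation carrying $R$, and put $B=|R|$. We regard simplices as sets of vertices, allowing the empty set. For $\sigma\in K$ put $k(\sigma)=n+1-\#\sigma$ and
\[
N_\sigma=\{y=(y_v)_{v\notin\sigma}\mid y_v\ge0,\ \sigma\cup\supp y\in K\},\qquad\|y\|=\max_v y_v.
\]
This is the infinite cone on the link of $\sigma$. It has dimension $k(\sigma)$ and inherits a conical divisor $R_\sigma$. For a vertex $v$ of the link and $c\ge0$ we have $\{y_v>c\}=(c,\infty)\times N_{\sigma\cup v}$, compatibly with the divisors. Identify $M$ with $\{\|y\|=n+1\}\subset N_\emptyset$. The cell dual to $\sigma\ne\emptyset$ is then
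\[
D_\sigma=\{y\in M\mid y_v=n+1\text{ for }v\in\sigma\}=\{y\in N_\sigma\mid\|y\|\le n+1\}.
\]
For every $\sigma\neq\emptyset$ we shall construct a structure $\A_\sigma$ on $N_\sigma$, with divisor $R_\sigma$, such that
\begin{equation}\label{eq:prod}
\A_\sigma=\R\times\A_{\sigma\cup v}\quad\text{on }\{y_v>k(\sigma)\},\text{ for every vertex $v$ of the link.}
\end{equation}
We first note two consequences of this condition.

Let $\sigma$ be possibly empty, put $k=k(\sigma)$, and suppose that all simplices properly containing $\sigma$ have been treated. By \eqref{eq:prod}, the structures $\R\times\A_{\sigma\cup v}$ on the sets $\{y_v>k-1\}$ agree on overlaps, so they define a structure on $\{\|y\|>k-1\}$. Near $L_\sigma=\{\|y\|=k\}$ it is the product of a structure $\mathcal L_\sigma$ on $L_\sigma$ with an interval. To see this, take increasing homeomorphisms $\psi_t$ of $[0,\infty)$, $|t|<\frac14$, forming an isotopy with $\psi_0=\id$, fixed on $[0,k-\frac12]$ and with $\psi_t(k)=k+t$. Then $(y,t)\mapsto(\psi_t(y_v))_v$ is a bicollar of $L_\sigma$. Near $y\in L_\sigma$ the structure is $\R^\rho\times\A_{\sigma\cup\rho}$, where $\rho=\{v\mid y_v>k-1\}$, and both $L_\sigma$ and its bicollar involve only the factor $\R^\rho$.

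Similarly, the structures $\R^\rho\times\A_\rho$ on the subsets $\{y_v>n\text{ for }v\in\rho\}$ of $N_\emptyset$ agree on overlaps. They define a microbundle $\xi$ over the union of the dual cells of the treated simplices, and $\xi$ is stably $\tau\A_\rho$ over $D_\rho$. Together with the $\A_\rho$ we shall construct a framing of $\xi$.

For all $\sigma\not\subset B$ let $\A_\sigma$ be unbranched. The union of their dual cells is $E$, over which we frame $\xi$ by Lemma~\ref{lem:frame}. Now take the simplices $\sigma\subset B$ in order of increasing $k=k(\sigma)$. The framing is given over $\partial D_\sigma$. It extends over the collar $\{k\le\|y\|\le n+1\}$ and so frames the structure $\mathcal L_\sigma$ on the sphere $L_\sigma\cong S^{k-1}$. We claim that $\mathcal L_\sigma$ is joined, as in Theorem~\ref{thm:real}, to the framed structure induced by a branched covering $f\colon L_\sigma\to S^{k-1}$.

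If $k=2$, let $f$ be a covering of the circle of degree $m_\sigma+1$. The two framings agree up to homotopy because $o_\varphi(\sigma)\equiv m_\sigma$.

If $k=3$, conditions (R1) and (R2) let us apply Lemma~\ref{lem:two}, which gives a map $f$ with the right divisor. At each branch point both $f$ and a chart of $\mathcal L_\sigma$ are equivalent to the same $w_e$. The germs of these equivalences can be chosen to preserve orientation, so they extend to a homeomorphism of $L_\sigma$. After composing with it, $f$ induces $\mathcal L_\sigma$. The two framings differ by a map $S^2\to\PL$, so they agree up to homotopy if the target is suitably oriented.

If $k\ge4$, the claim is Theorem~\ref{thm:real}, since the divisor on $L_\sigma$ is not zero.

Attach to $\{\|y\|\ge k\}$ the cylinder $L_\sigma\times[0,1]$ with this joining structure, and cap it off with the cone on $f$. The cone maps to a hemisphere of $S^k$, so the framing extends over it. The added ball, with its divisor, is homeomorphic relative to $L_\sigma$ to the cone $\{\|y\|\le k\}$ with the divisor $R_\sigma$. This defines $\A_\sigma$, satisfying \eqref{eq:prod}, and extends the framing over $D_\sigma$.

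At the end we have the structure $\mathcal L_\emptyset$ on $L_\emptyset=M$. Its divisor is $R$, and $\tau\mathcal L_\emptyset$ is stably $\xi$, which is framed.
\end{proof}

\section{A simplex of branch points}
A Lipschitz map between closed oriented $n$-manifolds is \emph{BLD} if its Jacobian is bounded below, almost everywhere, by a positive constant \cite{MV}. Such a map is quasiregular, and therefore open and discrete \cite{Ri}. Orientation-preserving PL branched coverings are BLD. By (R1), the branch set of a PL map has no \emph{free face}, that is, no $(n-3)$-simplex lying in exactly one of its $(n-2)$-simplices. For BLD maps this restriction disappears.

As we recall, a three-dimensional branch set with an end point, attributed to Church, is already described in \cite{MRV}. We have not checked that example and do not use it; we need a model that is the identity outside a spindle.

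\begin{proposition}\label{prop:arc}
There are a disc $\Delta\subset S^2$, a point $p\in\Int\Delta$ and a BLD self-map $u$ of $S^n=S^{n-3}*S^2$ with $B_u=S^{n-3}*p$, such that $u$ is the identity outside $S^{n-3}*\Delta$ and near every point of $(S^{n-3}*\partial\Delta)\smallsetminus S^{n-3}$.
\end{proposition}

\begin{proof}
Let $r\colon S^2\to S^2$ be obtained by bubbling along the five sides of a pentagon $p_1p_2p_3p_4p_5$. It has local degree $3$ at the vertices and is the identity outside five thin lenses. Draw an embedded path $\gamma=p_1p_3p_5p_2p_4$ that meets the lenses only at its vertices, with its first two edges inside the pentagon and its last two outside. Let $\Delta$ be a disc containing $\gamma$ and the lenses in its interior.

Place the four edges of $\gamma$ at distinct levels of $S^2\times S^1$. Each is a good arc for $r\times\id$. Indeed, the other lifts from an end $p_i$ lie in the spheres inserted along the two sides at $p_i$, and these spheres are unbranched over the opposite end, which is not adjacent to $p_i$. By Lemma~\ref{lem:band} we may perform surgery along four bands lying in the annulus $\gamma\times S^1$. The five circles of branch points become one simple closed curve in this annulus. It is non-zero in homology modulo $2$, so it is isotopic to $p_1\times S^1$. After composing with a homeomorphism, we have a branched self-covering of $S^2\times S^1$ with branch set $p\times S^1$, where $p=p_1$, which is the identity near the closure of $(S^2\smallsetminus\Delta)\times S^1$.

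Lift it to $S^2\times\R$, keeping it the identity outside $\Delta\times\R$, and identify $S^2\times\R$ with $\R^3\smallsetminus0$ by $(x,t)\mapsto2^tx$. The resulting map $u$ satisfies $u(2x)=2u(x)$. Hence $|u(x)|/|x|$ is bounded above and below, and the bounds for the derivative and the Jacobian on one shell hold on all shells. So $u$ extends to a BLD self-map of $\R^3\cup\infty=S^0*S^2$, whose branch set is the closed arc $S^0*p$. For $n>3$ take the join with the identity of $S^{n-4}$.
\end{proof}

\section{Polyhedra of branch points}
In this section $M$ is a closed connected orientable PL manifold of dimension $n\ge3$.

\begin{theorem}\label{thm:main}
A non-zero divisor $R$ on $M$ is the ramification divisor of a PL branched covering $M\to S^n$ if and only if it satisfies {\rm(R1)}, {\rm(R2)} and {\rm(R3)}.
\end{theorem}

\begin{proof}
The conditions are necessary by Proposition~\ref{prop:nec}. If they hold, Proposition~\ref{prop:exist} gives a framed branched structure with divisor $R$, and Theorem~\ref{thm:real} gives the covering.
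\end{proof}

\begin{theorem}\label{thm:set}
A non-empty subpolyhedron $B\subset M$ is the branch set of a PL branched covering $M\to S^n$ if and only if $B$ is purely $(n-2)$-dimensional, has no free face, and $M\smallsetminus B$ is stably parallelisable.
\end{theorem}

\begin{proof}
Necessity follows from $B_f=|R_f|$, (R1) and (R3). Conversely, choose a framing $\varphi$ of $M\smallsetminus B$. For each $(n-2)$-simplex $\sigma$ of $B$, let $m_\sigma\in\{2,3\}$ be congruent to $o_\varphi(\sigma)$. Then $R=\sum m_\sigma\sigma$ satisfies (R2) and (R3). If an $(n-3)$-simplex lies in exactly two of the $\sigma$, their coefficients are equal because $o_\varphi$ is a cocycle. If it lies in three or more, (R1) holds there because $3\le2+2$. So Theorem~\ref{thm:main} applies.
\end{proof}

\begin{theorem}\label{thm:bld}
A non-empty subpolyhedron $B\subset S^n$, $n\ge3$, is the branch set of a BLD map $S^n\to S^n$ if and only if it is purely $(n-2)$-dimensional. For $n=3$ the same holds with ``quasiregular'' or ``continuous, open and discrete'' in place of ``BLD''.
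\end{theorem}

\begin{proof}
For a continuous, open and discrete map $f$ we have $\dim B_f\le n-2$ \cite{Va}. Moreover $f(B_f\cap\Omega)$ has positive $(n-2)$-dimensional Hausdorff measure for every open set $\Omega$ meeting $B_f$ (\cite{MRV}, \cite[III.5]{Ri}). A Lipschitz image of a polyhedron of dimension at most $n-3$ has measure zero, and for $n=3$ so has any image of a point. This proves necessity.

Conversely, triangulate $S^n$ with $B$ as a subcomplex. For each $(n-2)$-simplex $\sigma$ of $B$ put $P_\sigma=\partial\sigma*D_\sigma$, where $D_\sigma$ is the barycentric dual cell. This ball is the union of the top simplices of the barycentric subdivision whose flags contain $\sigma$, so the $P_\sigma$ have disjoint interiors. A homeomorphism of pairs $(S^{n-3}*\Delta,S^{n-3}*p)\to(P_\sigma,\sigma)$ extends to a homeomorphism of $S^n$. Conjugating the map of Proposition~\ref{prop:arc} by it, we get a BLD map $u_\sigma$ with branch set $\sigma$, which is the identity outside $P_\sigma$ and near $\partial P_\sigma\smallsetminus\partial\sigma$.

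Define $f$ to be $u_\sigma$ on each $P_\sigma$ and the identity elsewhere. It is BLD. It branches along the interior of each $\sigma$, hence along all of $B$. Near any other point it agrees with the identity or with a single $u_\sigma$, and is a local homeomorphism.
\end{proof}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:set} give no control of the degree of the covering. For $n\ge4$ we do not claim that purity is necessary for general quasiregular maps. It fails for open discrete maps: the double suspension of the universal covering of the Poincar\'e sphere branches along a circle in $S^5$ (see \cite[\S7]{He}).
\end{remark}

\begin{corollary}
\begin{enumerate}
\item[(a)] Every non-empty closed PL submanifold of codimension two in $S^n$, $n\ge3$, is the branch set of a PL branched covering $S^n\to S^n$, with arbitrarily prescribed generic local degrees $e_i\ge2$ along its components.
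\item[(b)] Let $n=3$ or $4$, and let $L\subset M$ be a non-empty closed submanifold of codimension two with components $L_i$. Then $\sum(e_i-1)L_i$, $e_i\ge2$, is the ramification divisor of a PL branched covering $M\to S^n$ if and only if its class modulo $2$ is dual to $w_2(M)$. In particular, every link in a closed connected orientable $3$-manifold is a branch set.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition (R1) is automatic for submanifolds, and (R2) and (R3) are automatic in $S^n$. In (b), condition (R2) makes $M\smallsetminus L$ a spin manifold of homotopy dimension at most $3$, so (R3) follows from $\pi_2(\PL)=0$. For the last assertion take all $e_i=3$.
\end{proof}

\end{document}
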